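# A differentiability theorem for zero-cycles over complete discretely valued fields

Claude

*Autonomous unpublished manuscript*

**Contents.** Introduction. 1. Absolute differentials and tangent map. 2. A reciprocity lemma. 3. Interpolation lemmas. 4. Presentation theorem. 5. Derivatives of characters. 6. Proof of main theorem. 7. Applications of main theorem.

## Introduction

By a variety we mean a smooth projective geometrically integral scheme of positive dimension over a field. For a variety $V$ over $K$, write $A_0(V)\subset \mathrm{CH}_0(V)$ for the classes of degree zero, and $T(V)$ for the kernel of the Albanese map $\phi_V:A_0(V)\to \mathrm{Alb}_V(K)$.

Mumford [Mu] showed that holomorphic 2-forms make $T(V)$ very large over $\mathbb C$. According to Bloch and Beilinson, this is an effect of transcendence. They expect $T(V)$ to be torsion over number fields. More generally, an exterior product of $r+2$ classes of degree zero should be torsion when $K$ has transcendence degree $r$ over $\mathbb Q$. Over local fields there is the following conjecture of Colliot-Thélène [CT], in the form given by Saito and Sato [SS1].

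**Conjecture 0.1.** *If $K$ is a finite extension of $\mathbb Q_p$, then $T(V)$ is the direct sum of a finite group and a divisible group.*

Saito and Sato treat the part prime to $p$, for varieties having a regular model with normal crossings. In [SS2] they study the quotient detected by the Brauer group. The $p$-part is known for certain products of curves ([RS], [GL]). Kerz, Esnault and Wittenberg relate it to a conjecture on thickenings of the special fibre ([KEW] Conjecture 10.1), towards which Lüders proved surjectivity results ([L1], [L2]).

This paper studies the $p$-part modulo torsion, for all varieties and with no hypothesis on the reduction. Imperfect residue fields are allowed, and the $p$-rank of the residue field turns out to play the role of the transcendence degree.

Let $K$ be a complete discretely valued field of characteristic zero. Assume that its residue field $\kappa$ has characteristic $p$ and that $[\kappa:\kappa^p]=p^r<\infty$. Put
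$$\overline{\mathrm{CH}}_0(V):=M\Big/\bigcap_n p^nM,\qquad M:=\mathrm{CH}_0(V)/\text{torsion}.$$
The $p$-adic completion of $M$ is the completion of a free $\mathbb Z_p$-module. Hence a class vanishes in $\overline{\mathrm{CH}}_0(V)$ exactly when it is killed by every homomorphism $\mathrm{CH}_0(V)\to\mathbb Z_p$. We call these homomorphisms *characters*. No continuity is assumed.

Let $d=\dim V$. Let $\widehat\Omega^1_V$ be the bundle of continuous absolute differentials, which has rank $d+r$, and let $\widehat\Omega^q_V$ be its exterior powers. In §1 we attach to a tangent vector $\xi$ at $x\in V(L)$, with $L/K$ finite, a class
$$\theta_x(\xi)\in L\otimes_KH^d(V,\widehat\Omega^{d-1}_V).$$

**Theorem 0.2.** *For every character $\lambda$ there is a unique continuous $\mathbb Q_p$-linear form*
$$\delta_\lambda:H^d(V,\widehat\Omega^{d-1}_V)\longrightarrow\mathbb Q_p$$
*with the following property. For every finite extension $L/K$ and every analytic arc $\gamma$ in $V(L)$ with $\gamma(0)=x$ and $\gamma'(0)=\xi$,*
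$$\lim_{n\to\infty}p^{-n}\,\lambda\big(N_{L/K}([\gamma(p^n)]-[x])\big)=\delta_\lambda\big(\mathrm{Tr}_{L/K}\,\theta_x(\xi)\big).$$
*Moreover, $\delta_\lambda=0$ if and only if $x\mapsto\lambda(N_{L/K}[x])$ is locally constant on every $V(L)$.*

The first consequence is a local $p$-adic counterpart of the generalized Bloch conjecture. Its hypothesis is empty when $\kappa$ is perfect.

**Corollary 0.3 (Corollary 7.1).** *Assume $H^0(V,\Omega^q_{V/K})=0$ for $2\le q\le r+1$. Then each point of $V(K)$ has a neighbourhood $B$ such that every element of $T(V)$ which is a combination of points of $B$ vanishes in $\overline{\mathrm{CH}}_0(V)$.*

**Corollary 0.4 (Corollary 7.2).** *If $K$ is a finite extension of $\mathbb Q_p$, then $T(V)/\mathrm{torsion}$ is divisible.*

The next result is the $p$-adic counterpart of the bound of Bloch and Beilinson.

**Theorem 0.5 (Theorems 7.3 and 7.4).** *Let $V_1,\dots,V_n$ be varieties over $K$, and let $z_i\in A_0(V_i)$ for $2\le i\le n$. If $n\ge r+2$, then the map*
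$$V_1(K)\longrightarrow\overline{\mathrm{CH}}_0(V_1\times\dots\times V_n),\qquad x\longmapsto[x]\times z_2\times\dots\times z_n$$
*is locally constant. For every $r$, there is a field $K$ over which this fails for $n=r+1$.*

These results fall short of Conjecture 0.1. Characters do not see torsion, so the finiteness of $T(V)/p$ is not obtained. I also do not determine which linear forms occur as $\delta_\lambda$.

Theorem 0.2 rests on a purely algebraic statement.

**Theorem 0.6 (Theorem 4.1).** *Let $V$ be a variety of dimension $d$ over an algebraically closed field $k$ of characteristic zero. Then $H^d(V,\Omega^{d-1}_{V/\mathbb Q})$ is the quotient of $\bigoplus_{x\in V(k)}T_xV$ by the span of the first-order motions of reduced zero-dimensional complete intersections.*

Bloch [Bl] introduced such cohomology groups as formal tangent spaces to Chow groups. Green and Griffiths [GG] described the formal tangent space of a surface by arcs of cycles, and explained why absolute differentials must appear. Their work is the model for Theorem 0.6. A $K$-theoretic treatment in all dimensions is in [DHY], and the $p$-adic deformation theory is in [BEK]. The version above uses only reduced points and motions that come from actual rational equivalences, which is why it can be applied to a character.

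The proof has three ingredients. The first is a reciprocity law for traces along a finite projection to $\mathbb P^d$. Passing to traces is a classical device in the converse to Abel's theorem [Gr]. The second is the recognition of derivations from a functional equation. This is the mechanism behind the identity $\mathbb G_a\otimes\mathbb G_m=\Omega^1$ for reciprocity functors [IR]. The third is an estimate, obtained from families of Jacobians, which makes every character differentiable and forces these derivations to be continuous.

## 1. Absolute differentials and tangent map

Let $V$ be a variety of dimension $d$ over a field $k$ of characteristic zero, and put $\omega_V=\Omega^d_{V/k}$. For a quasi-coherent sheaf $\mathcal F$ and a $k$-vector space $E$, Serre duality and passage to the limit give
$$\mathrm{Hom}_k(H^d(V,\mathcal F),E)=\mathrm{Hom}_{\mathcal O_V}(\mathcal F,\omega_V\otimes_kE).\tag{1.1}$$
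Evaluation at $x\in V(k)$ on the right defines a map
$$i_x:\mathcal F(x)\otimes\omega_V(x)^{-1}\longrightarrow H^d(V,\mathcal F).$$
It is natural in $\mathcal F$ and compatible with external products.

The absolute differential $\mathfrak m_x/\mathfrak m_x^2\to\Omega^1_{V/\mathbb Q}(x)$ induces sections
$$s_x:\Omega^q_{V/k}(x)\longrightarrow\Omega^q_{V/\mathbb Q}(x)$$
of the natural projections. Contraction identifies $T_x$ with $\Omega^{d-1}_{V/k}(x)\otimes\omega_V(x)^{-1}$.

**Definition 1.1.** Composing $s_x$ with $i_x$, for $q=d-1$ and $q=d$, we define
$$\theta_x:T_x\longrightarrow H^d(V,\Omega^{d-1}_{V/\mathbb Q}),\qquad c(x)\in H^d(V,\Omega^d_{V/\mathbb Q}).$$
The image of $c(x)$ in $H^d(V,\omega_V)=k$ is $1$.

For $\Phi:\Omega^{d-1}_{V/\mathbb Q}\to\omega_V\otimes E$, put $\Phi_x=\Phi\circ\theta_x:T_x\to E$, using (1.1). If $u_1,\dots,u_d$ generate $\mathfrak m_x$ and $\partial_1,\dots,\partial_d$ is the dual basis of $T_x$, then
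$$\Phi_x(\partial_i)\,du_1\wedge\dots\wedge du_d=(-1)^{i-1}\,\Phi\Big(\bigwedge_{j\ne i}du_j\Big)(x).\tag{1.2}$$
The differentials on the right are absolute. This formula also defines $\Phi_x$ when $\Phi$ is given only near $x$.

Now let $K$ be as in the introduction, and put
$$\widehat\Omega_K=\big(\varprojlim_n\Omega^1_{\mathcal O_K/\mathbb Z}/p^n\big)[1/p].$$
We use the following standard facts.

- The differentials of lifts of a $p$-basis of $\kappa$ form a basis of $\widehat\Omega_K$, so $\dim_K\widehat\Omega_K=r$.
- For $L/K$ finite, $\widehat\Omega_L=L\otimes_K\widehat\Omega_K$.
- A derivation from $K$ to a $K$-Banach space which is bounded on $\mathcal O_K$ factors through $\widehat\Omega_K$.

Let $N$ be the kernel of the surjection $\Omega^1_{K/\mathbb Q}\to\widehat\Omega_K$. We set $\widehat\Omega^1_V=\Omega^1_{V/\mathbb Q}/(N\otimes_K\mathcal O_V)$, so that there is an exact sequence
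$$0\longrightarrow\widehat\Omega_K\otimes_K\mathcal O_V\longrightarrow\widehat\Omega^1_V\longrightarrow\Omega^1_{V/K}\longrightarrow0.\tag{1.3}$$
The images of $\theta_x(\xi)$ and $c(x)$ in the cohomology of $\widehat\Omega^q_V$ are denoted by the same symbols.

## 2. A reciprocity lemma

In §§2–4 the field $k$ is algebraically closed of characteristic zero, $\Omega=\Omega^1_{k/\mathbb Q}$, and $E$ is any $k$-vector space.

**Definition 2.1.** Let $\mathcal O(1)$ be very ample on $V$. Let $f_i\in H^0(V,\mathcal O(m_i))$, with $m_i\ge1$ and $1\le i\le d$, define a finite reduced scheme $Z$, and let $h\in H^0(V,\mathcal O(m_1))$. For $x\in Z$ define $v_x\in T_x$ by
$$df_1(v_x)=h(x),\qquad df_i(v_x)=0\quad(i>1).$$
The element $(v_x)_{x\in Z}$ of $\bigoplus_xT_x$ is called a *motion*. It is the velocity of $Z$ when $f_1$ is replaced by $f_1-\varepsilon h$.

A family $w=(w_x)_{x\in V(k)}$ of linear maps $w_x:T_x\to E$ is *reciprocal* if $\sum_{x\in Z}w_x(v_x)=0$ for every motion.

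**Lemma 2.2.** *For $\Phi:\Omega^{d-1}_{V/\mathbb Q}\to\omega_V\otimes E$, the family $(\Phi_x)$ is reciprocal.*

*Proof.* Let $C$ be the complete intersection curve $f_2=\dots=f_d=0$. It is smooth along $Z$. The form $df_2\wedge\dots\wedge df_d$ is a section of $\Omega^{d-1}_{V/\mathbb Q}(m_2+\dots+m_d)|_C$. By adjunction, $\Phi$ sends it to an element $\eta\in H^0(C,\omega_C)\otimes E$. By (1.2), $\Phi_x(v_x)$ is the residue of $h\eta/f_1$ at $x$, up to a sign independent of $x$. The residue theorem on $C$ gives the assertion. ∎

**Setting 2.3.** Choose $t_0,\dots,t_d\in H^0(V,\mathcal O(1))$ without common zeros. They define a finite flat map $\pi:V\to\mathbb P^d$. Put
$$x_i=t_i/t_0,\qquad R=k[x_1,\dots,x_d],\qquad A=\Gamma(V-\{t_0=0\},\mathcal O_V).$$
Let $U\subset\mathbb A^d$ be a nonempty principal open subset over which $\pi$ is étale. We identify the tangent spaces of $\pi^{-1}(U)$ with $k^d$. Given a reciprocal family $w$ and $h\in A$, put
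$$G_h(y;\xi)=\sum_{\pi(P)=y}h(P)\,w_P(\xi)\qquad(y\in U(k),\ \xi\in k^d).$$

**Lemma 2.4.** *Let $e\ge2$ be such that $t_0^eh$ extends to a section of $\mathcal O(e)$. Let $s\mapsto y_0+sv$ be a line meeting $U$, and let $\xi\in k^d$. Put $G(s)=G_h(y_0+sv;\xi)$, defined on a cofinite set $S\subset k$.*

1. *If $\xi$ is proportional to $v$, then $G$ is a polynomial of degree at most $e-2$.*
2. *In general $G(s)=a(s)+b(s)(ds)$, where $a\in E[s]$ and $b\in\mathrm{Hom}_k(\Omega,E)[s]$ have degree less than $2e$.*

*Proof.* After an affine change of coordinates, the line is the $x_1$-axis and $s=x_1$.

(1) We may assume $\xi=v$. Let $u$ be a monic polynomial of degree $e$ with simple roots in $S$. Take the motion given by $f_1=t_0^eu(t_1/t_0)$, by $f_i=t_i$ for $i>1$, and by the section $t_0^eh$. It yields
$$\sum_{u(s)=0}G(s)/u'(s)=0.$$
If we fix all roots but one, this is the Lagrange interpolation formula for $G$.

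(2) By (1) we may assume that $\xi$ is not proportional to $v$, and then that $\xi=\partial/\partial x_2$. We proceed in three steps.

**Step 1.** Let $u_1,u_2$ be monic of the same degree $m\ge2e$, with simple roots in $S$, and with $\deg(u_2-u_1)\le m-2e$. We claim that
$$\sum_{u_1(s)=0}G(s)=\sum_{u_2(s)=0}G(s).\tag{2.1}$$

Let $U_j(t_0,t_1)$ be the homogenization of $u_j$, and write $U_2-U_1=t_0^{2e}Q$. For $\beta,\gamma\in k$ put
$$g=t_0^e-\beta t_2^e,\qquad g_1=U_1-\gamma t_2^m,\qquad g_2=g_1+g^2Q.$$
Then $g_j\equiv U_j$ modulo $t_2^2$.

Consider the plane $\Pi=\{t_3=\dots=t_d=0\}$. There $g$ and $g_1$ have no common zero on the line $t_2=0$. Off this line, $(t_0^e/t_2^e,\,U_1/t_2^m)$ is a finite map to $\mathbb A^2$. So for general $\beta,\gamma$ the curves $g=0$ and $g_1=0$ meet transversally, in a finite subset $Y$ of $U\cap\Pi$.

For $j=1,2$, take the motion given by
$$f_1=t_2g,\qquad f_2=g_j,\qquad f_i=t_i\quad(i>2),$$
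and by the section $t_0^{e+1}h$. Its support is reduced. It is the disjoint union of $\pi^{-1}(Y)$ and the preimage of the roots of $u_j$ on the $x_1$-axis.

On $\pi^{-1}(Y)$ we have $dg_1=dg_2$, so the two motions agree there. At a point $P$ of the other part we have $df_1=dx_2$ and $df_2=u_j'\,dx_1$ in affine coordinates, so $v_P=h(P)\xi$. Subtracting the two relations gives (2.1).

**Step 2.** For a divisor $D=\sum n_s[s]$ on $S$, put $G(D)=\sum n_sG(s)$ and
$$\sigma(D)=\Big(\sum n_s,\ \sum n_ss,\ \dots,\ \sum n_ss^{2e-1}\Big)\in\mathbb Z\oplus k^{2e-1}.$$
By (2.1) and Newton's identities, $G(D)$ depends only on $\sigma(D)$ when $D$ is reduced and effective of degree at least $2e$.

Every element of $\mathbb Z_{\ge2e}\times k^{2e-1}$ is $\sigma(D)$ for such a $D$, and $D$ can be chosen to avoid any given finite set. Indeed, the constant term of its defining polynomial is unconstrained. We thus get a function on this semigroup. It is additive, as one sees by choosing disjoint divisors, so it extends to a homomorphism on $\mathbb Z\oplus k^{2e-1}$. Comparing $D$ with $D+[s]$, we obtain
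$$G(s)=\varphi_0+\sum_{i=1}^{2e-1}\varphi_i(s^i),$$
where $\varphi_0\in E$ and the maps $\varphi_i:k\to E$ are additive.

**Step 3.** Applying the same argument to $x_1h$ gives $sG(s)=\psi_0+\sum_i\psi_i(s^i)$. Replace $s\ne0$ by $ns$, for almost all integers $n$, and compare powers of $n$. We get
$$s\,\varphi_i(s^i)=\psi_{i+1}(s^{i+1})\qquad(s\in k,\ i\ge1).$$
Now replace $s$ by $1+ns$ and compare the coefficients of $n$ and $n^2$:
$$s\varphi_i(1)+i\varphi_i(s)=(i+1)\psi_{i+1}(s),$$
$$is\varphi_i(s)+\tbinom i2\varphi_i(s^2)=\tbinom{i+1}2\psi_{i+1}(s^2).$$
Eliminating $\psi_{i+1}$, we find that $\partial_i(s):=\varphi_i(s)-s\varphi_i(1)$ satisfies $\partial_i(s^2)=2s\,\partial_i(s)$. By polarization, $\partial_i$ is a derivation. Hence
$$\varphi_i(s^i)=s^i\varphi_i(1)+is^{i-1}\partial_i(s),$$
which proves (2). ∎

## 3. Interpolation lemmas

A map from a $k$-vector space to $E$ is called *polynomial* if it is a finite sum of maps $z\mapsto B(z,\dots,z)$ with $B$ multilinear over $k$. In this section $U$ is any nonempty open subset of $\mathbb A^d$.

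**Lemma 3.1.** *Let $W\subset k$ be a $\mathbb Q$-subspace containing $1$, and let $\Omega_W\subset\Omega$ be the $k$-span of $dW$. Let $F$ be a polynomial map on $k^d\times\Omega_W^d$. If $F(y,dy)=0$ for all $y\in W^d\cap U$, then $F=0$.*

*Proof.* The set $\Gamma=\{(y,dy):y\in W^d\}$ is a $\mathbb Q$-vector space. It contains the vectors $(e_i,0)$, and hence spans $k^d\times\Omega_W^d$ over $k$. Take finitely many $\gamma_\nu\in\Gamma$, including the $(e_i,0)$. The polynomial $F(\sum c_\nu\gamma_\nu)$ vanishes at all rational points $(c_\nu)$ of a nonempty Zariski open set. It is therefore zero. ∎

**Lemma 3.2.** *Let $G:U(k)\to E$ and $m\ge1$. Assume that for each $i$, on every line in the direction of $x_i$ which meets $U$, the function $G$ has the form $a(s)+b(s)(ds)$ with $s=x_i$ and with $a,b$ of degree less than $m$. Then $G(y)=F(y,dy)$ for a polynomial map $F$ on $k^d\times\Omega^d$.*

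*Proof.* Put $X=k^m\oplus\Omega^m$ and $j(s)=(s^i,s^ids)_{0\le i<m}\in X$. By Lemma 3.1, the $j(s)$ span $X$ as $s$ runs through any cofinite set. The hypothesis says that on each such line $G$ is a linear function of $j(s)$. We show by induction on $d$, for all $E$, that $G(y)$ is a linear function of $j(y_1)\otimes\dots\otimes j(y_d)$.

Let $U'\subset\mathbb A^{d-1}$ be the projection of $U$. For $y'\in U'$ there is a unique $P(y')\in\mathrm{Hom}_k(X,E)$ with
$$G(y',t)=P(y')(j(t)).$$
It suffices to check the hypothesis for $P$.

Take finitely many points $y'_\nu\in U'$ on a line parallel to an axis, with parameters $s_\nu$, and suppose $\sum c_\nu j(s_\nu)=0$. For almost all $t$, the points $(y'_\nu,t)$ all lie in $U$, and then $\sum c_\nu G(y'_\nu,t)=0$. These $j(t)$ span $X$, so $\sum c_\nu P(y'_\nu)=0$. Thus $P$ is a linear function of $j(s)$ on the line. ∎

Let $T=k^d$, with dual basis $dx_1,\dots,dx_d$, and let $\Theta$ be any $k$-vector space. For $z\in\Theta^d=T\otimes\Theta$ and $\xi\in T$, put
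$$\tau(z;\xi)=\sum_i(-1)^{i-1}\xi_i\bigwedge_{j\ne i}(dx_j-z_j)\ \in\ \bigwedge^{d-1}(T^*\oplus\Theta).$$

**Lemma 3.3.** *The elements $\tau(z;\xi)$ span $\bigwedge^{d-1}(T^*\oplus\Theta)$. If $F(z;\xi)\in E$ is polynomial in $z$, linear in $\xi$, and satisfies*
$$F(z+\xi\otimes\zeta;\xi)=F(z;\xi)\qquad(\zeta\in\Theta),\tag{3.1}$$
*then $F=\Psi\circ\tau$ for a unique linear map $\Psi$.*

*Proof.* Identify $\bigwedge^{d-1}(T^*\oplus\Theta)$ with $\bigoplus_q\bigwedge^{q+1}T\otimes\bigwedge^q\Theta$ by contraction with $dx_1\wedge\dots\wedge dx_d$. The $q$-th component of $\tau(z;\xi)$ is then $\pm\,\xi\wedge z^q/q!$. It is homogeneous of degree $q$ in $z$, and its polarization is a nonzero multiple of
$$(\xi\wedge v_1\wedge\dots\wedge v_q)\otimes(\zeta_1\wedge\dots\wedge\zeta_q).$$
This proves the first assertion.

Each homogeneous component of $F$ satisfies (3.1). Let $B(v_1\otimes\zeta_1,\dots,v_q\otimes\zeta_q;\xi)$ be the symmetric polarization of the component of degree $q$. Differentiating (3.1) shows that $B$ vanishes whenever some $v_i$ equals $\xi$. So $B$ is alternating in $\xi,v_1,\dots,v_q$. By symmetry it is then alternating in $\zeta_1,\dots,\zeta_q$ as well. Hence it factors through $\bigwedge^{q+1}T\otimes\bigwedge^q\Theta$. ∎

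## 4. Presentation theorem

**Theorem 4.1.** *The map $\Phi\mapsto(\Phi_x)$ is a bijection from $\mathrm{Hom}(\Omega^{d-1}_{V/\mathbb Q},\omega_V\otimes E)$ onto the set of reciprocal families. Equivalently, by (1.1), the maps $\theta_x$ induce an isomorphism*
$$\Big(\bigoplus_{x\in V(k)}T_x\Big)\Big/\langle\text{motions}\rangle\ \xrightarrow{\ \sim\ }\ H^d(V,\Omega^{d-1}_{V/\mathbb Q}).$$

*Proof.* The map is well defined by Lemma 2.2. We use Setting 2.3, where $\Omega^1_{R/\mathbb Q}=R\otimes_k(T^*\oplus\Omega)$. At a point $P$ above $y\in U(k)$, the functions $x_j-y_j$ are local parameters. So (1.2) reads
$$\Phi_P(\xi)\,dx_1\wedge\dots\wedge dx_d=\Phi(\tau(dy;\xi))(P).\tag{4.1}$$

**Step 1: local uniqueness.** Suppose that $\Phi$ is defined on a nonempty open subset of $V$ and that all $\Phi_P$ vanish. Shrink $U$ so that this subset contains $\pi^{-1}(U)$. For $h\in A$, the trace of $h\Phi/(dx_1\wedge\dots\wedge dx_d)$ is a map
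$$\Psi:\Omega^{d-1}_{U/\mathbb Q}\longrightarrow\mathcal O_U\otimes E$$
with $\Psi(\tau(dy;\xi))(y)=0$ for all $y$ and $\xi$.

Restrict $\Psi$ to $\bigwedge^{d-1}(T^*\oplus\Omega_W)$ with $W$ of finite dimension, and clear denominators. Lemmas 3.1 and 3.3 show that the restriction is zero. As $W$ and $h$ are arbitrary and the trace form is perfect over $U$, the map $\Phi$ vanishes on $\pi^{-1}(U)$. Its target is torsion-free, so $\Phi=0$.

**Step 2: local existence.** Let $w$ be reciprocal. By Lemmas 2.4(2) and 3.2,
$$G_h(y;\xi)=F_h(y,dy;\xi),\tag{4.2}$$
where $F_h(y,z;\xi)$ is polynomial in $(y,z)$ and linear in $\xi$. It is unique by Lemma 3.1.

Let $\xi\in\mathbb Q^d$ and $y\in U(k)$. By Lemma 2.4(1), the expression $F_h(y+s\xi,\,dy+\xi\otimes ds;\,\xi)$ agrees for almost all $s$ with a polynomial in $s$ alone. By Lemma 3.1 in one variable,
$$F_h(y+s\xi,\,dy+\xi\otimes\zeta;\,\xi)$$
is independent of $\zeta\in\Omega$. Put $s=0$ and apply Lemma 3.1 in the variable $y$. We find that $F_h(y,\cdot\,;\cdot)$ satisfies (3.1) for $\xi\in\mathbb Q^d$, and hence for all $\xi$ by Zariski density.

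Applying Lemma 3.3 to the coefficient of each monomial in $y$, we get an $R$-linear map
$$\Psi_h:\Omega^{d-1}_{R/\mathbb Q}\longrightarrow R\otimes E,\qquad F_h(y,z;\xi)=\Psi_h(\tau(z;\xi))(y).\tag{4.3}$$
By uniqueness, $h\mapsto\Psi_h$ is $R$-linear. Since $\pi$ is finite étale over $U$, there is a unique $\Phi$ on $\pi^{-1}(U)$ such that $\Psi_h$ is the trace of $h\Phi/(dx_1\wedge\dots\wedge dx_d)$ for all $h$. By (4.1)–(4.3),
$$\sum_{\pi(P)=y}h(P)\,w_P(\xi)=\sum_{\pi(P)=y}h(P)\,\Phi_P(\xi)\qquad(h\in A).$$
Hence $w_P=\Phi_P$ on $\pi^{-1}(U)$.

**Step 3: gluing.** By Bertini's theorem, $d$ general hyperplanes through a given point cut out a finite reduced scheme. So the sets $\pi^{-1}(U)$ cover $V$ as $\pi$ and $U$ vary. The maps of Step 2 agree on overlaps by Step 1. ∎

## 5. Derivatives of characters

Let $V$ be a variety over $K$ and let $\lambda$ be a character. For $L/K$ finite and $x\in V(L)$, put $\lambda_L(x)=\lambda(N_{L/K}[x])$.

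**Proposition 5.1.** *Every $x\in V(L)$ has an analytic coordinate neighbourhood $B\simeq\mathcal O_L^d$, independent of $\lambda$, with the following properties.*

1. *There are a constant $C$ and $\mathbb Q_p$-linear maps $D_y:L^d\to\mathbb Q_p$, for $y\in B$, such that for $\xi\in\mathcal O_L^d$*
$$|D_y(\xi)|\le C|\xi|,\qquad|\lambda_L(y+\xi)-\lambda_L(y)-D_y(\xi)|\le C|\xi|^{3/2}.$$
2. *For $y\in B$, $s\in\mathcal O_L$ and $1\le i\le d$, the function $c\mapsto\lambda_L(y+cse_i)$ on $\mathbb Z_p$ is given by one convergent power series.*

*Proof.* By Bertini's theorem, choose sections $t_0,\dots,t_d$ of a very ample bundle on $V_L$ such that the $x_i=t_i/t_0$ are local parameters at $x$ and each curve $\{t_j=0:j\ne0,i\}$ is smooth. These curves are geometrically connected.

Fix $i$. The curves $C_a=\{t_j=a_jt_0:j\ne0,i\}$ form a smooth proper family near $a=0$. Let $J_a$ be their Jacobians. The exponential of the relative Jacobian converges in a neighbourhood of the origin of $J_0$. So there is a lattice $\Lambda\subset L^g$ and, for all small $a$, an open embedding of groups $\Lambda\to J_a(L)$ which is analytic in $a$.

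The points $y$ and $y+se_i$ lie on the same curve $C_a$. This curve has an $L$-point, so $J_a(L)=A_0(C_a)$. Shrink the neighbourhood and rescale the coordinates. Then $[y+se_i]-[y]$ corresponds to an element $\ell(y,s)\in\Lambda$, where $\ell$ is a power series converging on $\mathcal O_L^{d+1}$ and
$$\ell(y,s)=s\,\ell_1(y)+O(|s|^2)$$
uniformly in $y$.

The character $\lambda$ induces an additive map $\mu_a:\Lambda\to\mathbb Z_p$. It sends $p^n\Lambda$ into $p^n\mathbb Z_p$. It therefore extends to a $\mathbb Q_p$-linear map on $L^g$ whose norm is bounded independently of $a$. We have
$$\lambda_L(y+se_i)-\lambda_L(y)=\mu_a(\ell(y,s)).\tag{5.1}$$
This proves (2). It also shows that $\lambda_L$ is Lipschitz on $B$.

Put $D_{y,i}(s)=\mu_a(s\ell_1(y))$. Then $|D_{y,i}(s)|\le C|s|$, and $D_{y,i}(s)$ differs from (5.1) by at most $C|s|^2$. If $|y-y'|\le\epsilon\le1$, it follows that
$$|D_{y,i}(s)-D_{y',i}(s)|\le C\max(\epsilon,|s|^2)\qquad(s\in\mathcal O_L).$$
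Multiply $s$ by a power of $p$ so that $|s|$ is comparable to $\epsilon^{1/2}$. By $\mathbb Q_p$-linearity we get, for all $s$,
$$|D_{y,i}(s)-D_{y',i}(s)|\le C'\epsilon^{1/2}|s|.$$
Now put $D_y(\xi)=\sum_iD_{y,i}(\xi_i)$. Passing from $y$ to $y+\xi$ one coordinate at a time gives (1). ∎

By (1), the limit in Theorem 0.2 exists and equals $D_x(\xi)$. So we obtain a continuous $\mathbb Q_p$-linear map $D^L_x:T_x\to\mathbb Q_p$ which does not depend on coordinates.

**Lemma 5.2.**

1. *For $L'/L$ finite, $x\in V(L)$ and $\xi\in T_x\otimes_LL'$, we have $D_x^{L'}(\xi)=D_x^L(\mathrm{Tr}_{L'/L}\,\xi)$.*
2. *If $D_y^L=0$ for all $y\in B$, then $\lambda_L$ is constant on $B$.*

*Proof.* (1) By additivity we may assume that $\xi$ is tangent to one of the coordinate curves through $x$. That curve is defined over $L$, and the logarithm of its Jacobian turns the norm into the trace.

(2) The power series of Proposition 5.1(2) have derivative zero. ∎

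## 6. Proof of main theorem

We prove Theorem 0.2. Let $k$ be an algebraic closure of $K$.

For $L/K$ finite, let $L^\vee$ be the space of continuous $\mathbb Q_p$-linear maps $L\to\mathbb Q_p$. It is an $L$-Banach space, with $(a\varphi)(b)=\varphi(ab)$. The trace form identifies $L^\vee$ with $L\otimes_KK^\vee$. The inclusion $L^\vee\subset L'^\vee$ then becomes composition with $\mathrm{Tr}_{L'/L}$. Put
$$E=k\otimes_KK^\vee=\bigcup_LL^\vee.$$

**Step 1.** For $x\in V(L)$ and $\xi\in T_x$, define $w_x(\xi)\in L^\vee$ by
$$w_x(\xi)(a)=D_x^L(a\xi).$$
This is $L$-linear in $\xi$. By Lemma 5.2(1) it is compatible with enlarging $L$. We thus get a Galois equivariant family $w$ of linear maps on the tangent spaces of $V_k$, with values in $E$.

This family is reciprocal. Indeed, take a motion, and choose $L$ over which its defining sections and all points of $Z$ are rational. Fix $a\in L$. The family
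$$Z_\varepsilon=\{f_1-\varepsilon ah=f_2=\dots=f_d=0\}$$
is finite étale near $\varepsilon=0$. For small $\varepsilon$ it therefore consists of analytic arcs $\gamma_x(\varepsilon)$, $x\in Z$, with $\gamma_x'(0)=av_x$. The class of $Z_\varepsilon$ in $\mathrm{CH}_0(V_L)$ is constant. Differentiating gives $\sum_xD_x^L(av_x)=0$, as required.

By Theorem 4.1 there is a unique $\Phi:\Omega^{d-1}_{V_k/\mathbb Q}\to\omega_{V_k}\otimes E$ with $w_x=\Phi_x$ for all $x$.

**Step 2.** We show that $\Phi$ factors through $k\otimes_K\widehat\Omega^{d-1}_V$. Use the notation of §4, and fix $h\in A$ and $\xi\in\mathbb Q^d$.

Choose $y_0\in U(k)$. Choose $L$ such that $\pi$, $h$, $y_0$ and all points above $y_0$ are defined over $L$. Then $\pi$ splits analytically over a ball $y_0+\Lambda$, where $\Lambda=p^m\mathcal O_L^d$. By Proposition 5.1(1), the function $G_h(\cdot\,;\xi)$ takes bounded values in $L^\vee$ on this ball when $m$ is large.

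Write $\jmath u=(u,du)$ for $u\in L^d$. Expand $F_h(\cdot\,;\xi)$ around $\jmath y_0$ into symmetric $k$-multilinear forms $B_q$. Then
$$G_h(y_0+u;\xi)=\sum_qB_q(\jmath u,\dots,\jmath u)\qquad(u\in\Lambda).$$
The map $\jmath$ is additive. Taking finite differences, we see that the values $B_q(\jmath u_1,\dots,\jmath u_q)$, with $u_i\in\Lambda$, form a bounded subset of $L^\vee$.

Fix $q\ge1$, elements $u_2,\dots,u_q\in\Lambda$, and an index $i$. Since $(0,e_i\otimes da)=\jmath(ae_i)-a\,\jmath(e_i)$, the map
$$a\longmapsto B_q\big((0,e_i\otimes da),\jmath u_2,\dots,\jmath u_q\big)$$
is a derivation $L\to L^\vee$ which is bounded on $\mathcal O_L$. It factors through $\widehat\Omega_L$.

The set $\jmath\Lambda$ spans $k^d\times\Omega^d$ over $k$. So $B_q$ vanishes as soon as one argument lies in $0\times(k\otimes_KN)^d$. Therefore $F_h(y,z;\xi)$ depends only on the image of $z$ in $(k\otimes_K\widehat\Omega_K)^d$.

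By Lemma 3.3, applied with $\Theta=k\otimes_K\widehat\Omega_K$ and with $\Theta=\Omega$, the map $\Psi_h$ kills the forms in the ideal generated by $N$. This holds for every $h$. So $\Phi$ kills these forms over $U$, and hence everywhere.

**Step 3.** Put $H=H^d(V,\widehat\Omega_V^{d-1})$, a finite-dimensional $K$-vector space. By Step 2 and (1.1), we may regard $\Phi$ as a $k$-linear map $k\otimes_KH\to k\otimes_KK^\vee$. It is Galois equivariant by uniqueness, so it sends $H$ into $K^\vee$. Define
$$\delta_\lambda(\alpha)=\Phi(\alpha)(1).$$
This form is continuous, and
$$D_x^L(\xi)=w_x(\xi)(1)=\delta_\lambda(\mathrm{Tr}_{L/K}\,\theta_x(\xi)).$$

The $\theta_x(\xi)$ span $k\otimes_KH$ by Theorem 4.1. So their traces generate $H$ as a group, and $\delta_\lambda$ is unique. In particular, $\delta_\lambda=0$ if and only if all $D^L_x$ vanish. The last assertion of the theorem now follows from Lemma 5.2(2). ∎

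## 7. Applications of main theorem

By (1.3), the sheaf $\widehat\Omega^{d-1}_V$ has a filtration with graded pieces
$$\Omega^{d-q}_{V/K}\otimes_K\bigwedge^{q-1}\widehat\Omega_K\qquad(1\le q\le r+1).$$
The group $H^d(V,\Omega^{d-q}_{V/K})$ is dual to $H^0(V,\Omega^q_{V/K})$. The quotient with $q=1$ gives a surjection
$$H^d(V,\widehat\Omega_V^{d-1})\longrightarrow H^0(V,\Omega^1_{V/K})^*=\mathrm{Lie}\,\mathrm{Alb}_V.\tag{7.1}$$
By (1.2), its composite with $\theta_x$ is the differential of the Albanese map.

**Corollary 7.1.** *Assume $H^0(V,\Omega^q_{V/K})=0$ for $2\le q\le r+1$. Then every $x\in V(K)$ has a neighbourhood $B$ such that*
$$\lambda([y]-[x])=\delta_\lambda\big(\log\phi_V([y]-[x])\big)$$
*for all $y\in B$ and all characters $\lambda$. In particular, Corollary 0.3 holds.*

*Proof.* Under the hypothesis, (7.1) is bijective. Take $B$ as in Proposition 5.1, and so small that $\log\phi_V([y]-[x])$ is a convergent power series in $y$. The two sides have the same derivative by Theorem 0.2. Along $c\mapsto y+cse_i$ both are power series in $c\in\mathbb Z_p$. So their difference is constant on $B$, and it vanishes at $x$. ∎

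**Corollary 7.2.** *If $K$ is a finite extension of $\mathbb Q_p$, then $T(V)/\mathrm{torsion}$ is divisible.*

*Proof.* Here $r=0$, so (7.1) is bijective. Let $z\in T(V)$. By Bertini's theorem, $z$ comes from $A_0(C)$ for a smooth geometrically connected curve $\iota:C\hookrightarrow V$. Let $J$ be the Jacobian of $C$. The group $A_0(C)$ has finite index in $J(K)$. By Mattuck's theorem [Ma], it has a subgroup $\Lambda$ of finite index which $\log$ identifies with a lattice in $\mathrm{Lie}\,J$.

Let $\lambda$ be a character. On $\Lambda$ we have $\lambda\circ\iota_*=\mu\circ\log$ for a $\mathbb Q_p$-linear form $\mu$ on $\mathrm{Lie}\,J$. By Theorem 0.2, the forms $\mu$ and $\delta_\lambda\circ\iota_*$ agree on the traces of tangent vectors of $C$. These generate $\mathrm{Lie}\,J$. It follows that
$$\lambda(z)=\delta_\lambda(\log\phi_V(z))=0.$$
So $z$ is infinitely $p$-divisible in $\mathrm{CH}_0(V)/\text{torsion}$. The same holds for every prime $\ell\ne p$, because $\Lambda$ is $\ell$-divisible.

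Let $e$ be the order of the torsion subgroup of $\mathrm{Alb}_V(K)$. For any $n\ge1$ we can write $z=ne\,z'+t$ with $t$ torsion. Then $z'$ has degree zero and $\phi_V(z')$ is torsion. Hence $ez'$ and $t$ both lie in $T(V)$. ∎

**Theorem 7.3.** *For $n\ge r+2$, the map in Theorem 0.5 is locally constant.*

*Proof.* Put $V=V_1\times\dots\times V_n$ and $d_i=\dim V_i$. Let $\lambda$ be a character of $V$, and put $\lambda'(z)=\lambda(z\times z_2\times\dots\times z_n)$. The neighbourhoods of Proposition 5.1 do not depend on the character. By Lemma 5.2 it therefore suffices to show that the derivative of $\lambda'$ vanishes over a finite extension $L$ which splits cycles representing the $z_i$.

The maps $i_x$ and $s_x$ are compatible with products. So, up to a fixed sign,
$$\theta_{(x,y_2,\dots,y_n)}(\xi,0,\dots,0)=\theta_x(\xi)\boxtimes c(y_2)\boxtimes\dots\boxtimes c(y_n),$$
where $\boxtimes$ is induced by the wedge product. By Theorem 0.2, the derivative of $\lambda'$ along $\xi$ is
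$$\pm\,\delta_\lambda\,\mathrm{Tr}_{L/K}\big(\theta_x(\xi)\boxtimes c(z_2)\boxtimes\dots\boxtimes c(z_n)\big).$$

Since $z_i$ has degree zero, $c(z_i)$ maps to zero in $H^{d_i}(V_{i,L},\omega)$. It thus comes from the cohomology of the subsheaf $\widehat\Omega_L\wedge\widehat\Omega^{d_i-1}_{V_{i,L}}$. The wedge product of these $n-1$ subsheaves is zero, because $\dim_L\widehat\Omega_L=r<n-1$. ∎

Finally we show that the bound is sharp. Let $W=W(\overline{\mathbb F}_p)$, and put
$$k_0=W[1/p],\qquad K=k_0\{\{t_1\}\}\cdots\{\{t_r\}\}.$$
The residue field $\overline{\mathbb F}_p((t_1))\cdots((t_r))$ has $p$-rank $r$. Let $\mathcal E/W$ be the canonical lift of an ordinary elliptic curve. Then $\mathcal E[p^\infty]\simeq\mu_{p^\infty}\times\mathbb Q_p/\mathbb Z_p$. The corresponding isomorphism $\widehat{\mathcal E}\simeq\widehat{\mathbb G}_m$ identifies $1+p\mathcal O_K$ with an open subgroup of $\mathcal E(K)$. Let $o$ be the origin.

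**Theorem 7.4.** *For $m\ge3$, put $a_0=\exp(p^m/(t_1\cdots t_r))$ and $a_i=\exp(p^mt_i)$ for $1\le i\le r$. Then*
$$z=([a_0]-[o])\times\dots\times([a_r]-[o])$$
*is nonzero in $\overline{\mathrm{CH}}_0(\mathcal E_K^{r+1})$. Consequently, the map in Theorem 0.5 need not be locally constant for $n=r+1$.*

*Proof.* We use three known homomorphisms, each compatible as $N$ varies.

(a) The Galois symbol ([So], [RS])
$$\mathrm{CH}_0(\mathcal E_K^{r+1})\longrightarrow H^{r+1}(K,\mathcal E[p^N]^{\otimes(r+1)})$$
sends a closed point to the corestriction of the cup product of the Kummer classes of its coordinates. Project each factor to $\mu_{p^N}$, and use the isomorphism $H^{r+1}(K,\mu_{p^N}^{\otimes(r+1)})\simeq K^M_{r+1}(K)/p^N$ of [BK]. The resulting map sends $z$ to $\{a_0,\dots,a_r\}$.

(b) Kurihara's exponential [Ku], for the element $p^m$, is a homomorphism $\Omega^r_{\mathcal O_K/\mathbb Z}\to K^M_{r+1}(K)/p^N$ with
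$$a\,\frac{db_1}{b_1}\wedge\dots\wedge\frac{db_r}{b_r}\longmapsto\{\exp(p^ma),b_1,\dots,b_r\}\qquad(a\in\mathcal O_K,\ b_i\in\mathcal O_K^\times).$$

(c) Kato's residue homomorphism [Ka], applied $r$ times, gives a map $K^M_{r+1}(K)/p^N\to k_0^\times/p^N$. It sends $\{u,t_1,\dots,t_r\}$ to $u^{\pm1}$ for $u\in k_0^\times$.

We have
$$\frac1{t_1\cdots t_r}\,\frac{da_1}{a_1}\wedge\dots\wedge\frac{da_r}{a_r}=p^{mr}\,\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_r}{t_r}.$$
So (b) gives $\{a_0,\dots,a_r\}=\{\exp(p^{m(r+1)}),t_1,\dots,t_r\}$ modulo $p^N$.

Compose (a) with (c) and pass to the limit over $N$. We obtain a homomorphism to $\varprojlim k_0^\times/p^N=p^{\mathbb Z_p}\times(1+pW)$. Follow it by the logarithm on the second factor. The resulting homomorphism to $W$ sends $z$ to $\pm p^{m(r+1)}$. Since $W$ is torsion-free and $p$-adically separated, $z$ is nonzero in $\overline{\mathrm{CH}}_0$.

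Replacing the point $a_0$ by its multiple by $p^j$ multiplies $z$ by $p^j$, and $p^jz$ is still nonzero. These multiples tend to $o$, which proves the last assertion. ∎
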